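\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\bb}{\mathfrak b}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\GL}{GL}

\title{Singularities of completely ramified hypersurfaces of finite morphisms}
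\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f\colon Y\to X$ be a finite surjective morphism of complex manifolds, and
let $D\subset X$ be a reduced hypersurface such that $f^*D$ has no component of
multiplicity one. We prove that $D$ is locally the discriminant of a finite
complex reflection group. If all multiplicities are at least six, then $D$ has
normal crossings, and this bound is optimal. This strengthens the theorem of
Broustet and H\"oring on totally invariant hypersurfaces. For endomorphisms of
$\PP^n$ we classify all such divisors; in particular they are unions of
hyperplanes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

Let $f\colon Y\to X$ be a finite surjective morphism of complex manifolds of
dimension $n$. For a prime divisor $P\subset X$ we denote by $m_f(P)$ the
\emph{smallest} coefficient of $f^*P$. This is the multiplicity used by Campana
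to define the orbifold base of a morphism \cite{Cam04}. We call a reduced
hypersurface $D\subset X$ \emph{completely ramified} if $m_f(P)\geq 2$ for every
irreducible component $P$ of $D$.

The model example comes from a finite group $G\subset\GL_n(\C)$ generated by
complex reflections. The quotient $\C^n/G$ is smooth, and the image of the
reflecting hyperplanes, called the \emph{discriminant} of $G$, is completely
ramified for $\C^n\to\C^n/G$.

Other examples come from dynamics. Suppose that $f$ is a polarised endomorphism of
a projective manifold and that $D$ is totally invariant, i.e.\ $f^{-1}(D)=D$.
After passing to an iterate one has $f^*D=qD$ with $q>1$
\cite[Lemma 2.1]{BH26}. In this situation Broustet and H\"oring showed that
$(X,D)$ is log-canonical \cite{BH14} and that $D$ is smooth or not normal
\cite[Theorem 1.2]{BH26}. More precisely, $D_{\sing}$ has pure codimension one in
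$D$, and $D$ has normal crossings at its general points. They deduced that totally
invariant prime divisors in $\PP^4$ are linear. Since then Luo and Meng
\cite{LM26} have proved the linearity of all totally invariant subvarieties of
$\PP^n$, and Matsuzawa and Yoshikawa \cite{MY26} have shown that they are
coordinate subspaces in a common coordinate system.

We determine the singularities of $D$ at every point, assuming only that $D$ is
completely ramified.

\begin{theorem}\label{thm:main}
Let $f\colon Y\to X$ be a finite surjective morphism of complex manifolds of
dimension $n$. Let $D=\sum D_i\subset X$ be a reduced hypersurface, and let $m_i$
be any integers with $2\leq m_i\leq m_f(D_i)$.

Then for every $x\in X$ there are a finite complex reflection group
$G\subset\GL_n(\C)$ and an isomorphism of germs $(X,x)\simeq(\C^n/G,0)$ which
identifies $D$ with the discriminant of $G$. The pointwise stabiliser of every
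reflecting hyperplane lying over $D_i$ has order $m_i$.
\end{theorem}

By the model example the converse holds, so the theorem gives the exact list of
possible singularities. The freedom to choose the $m_i$ makes this list short when
the multiplicities are large. Define the product of two pairs to be
$(X_1\times X_2,\ D_1\times X_2+X_1\times D_2)$.

\begin{corollary}\label{cor:list}
In the situation of Theorem \ref{thm:main}, set $m=\min_i m_f(D_i)$.
\begin{enumerate}
\item The divisor $D$ is free and locally weighted homogeneous, and $D_{\sing}$ is
empty or of pure codimension one in $D$.
\item If $m\geq 3$, then $(X,D)$ is locally a product of copies of
$(\C,\emptyset)$, of $(\C,\{0\})$, of the plane curves $x^2=y^3$, $x^2=y^4$,
$x^2=y^5$, and of the discriminants of the Coxeter groups $A_3$ and $A_4$.
\item If $m\geq 4$, only $(\C,\emptyset)$, $(\C,\{0\})$ and the cusp $x^2=y^3$
occur.
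\item If $m\geq 6$, then $D$ has normal crossings.
\end{enumerate}
Every germ listed in {\rm(2)} occurs with all multiplicities equal to $3$, and
every germ listed in {\rm(3)} occurs with all multiplicities equal to $5$.
\end{corollary}

Under iteration the multiplicities along a totally invariant divisor grow, so we
get:

\begin{corollary}\label{cor:dyn}
Let $f$ be a finite surjective endomorphism of a complex manifold, and let $D$ be
a totally invariant reduced hypersurface with finitely many components. Suppose
that each component lies in the ramification locus of some iterate of $f$, which
is automatic if $f$ is polarised. Then $D$ has normal crossings.
\end{corollary}

A rational function has at most three completely ramified values. The next result
extends this to all dimensions. It shows that the linearity of totally invariant
divisors does not depend on their invariance.

\begin{corollary}\label{cor:pn}
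Let $f\colon\PP^n\to\PP^n$ be a finite morphism. Then every prime divisor $P$ with
$m_f(P)\geq2$ is a hyperplane. In suitable coordinates, and for some $a,b\geq0$
with $2a+b\leq n+1$, these divisors are exactly
\[
\{X_{2j}=0\},\ \{X_{2j+1}=0\},\ \{X_{2j}=X_{2j+1}\}\quad(0\leq j<a)
\]
and $\{X_l=0\}$ for $2a\leq l<2a+b$. On each of the $a$ triples, the values of
$m_f$ are, up to order, $(2,2,m)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$.

Conversely every such arrangement is completely ramified, with the prescribed
multiplicities, for some $f$. In particular the maximal number of completely
ramified prime divisors is $\lfloor 3(n+1)/2\rfloor$.
\end{corollary}

For $n=2$ this should be compared with Gurjar's work \cite{Gur03} on the
ramification of self-maps of the plane. The result closest to Theorem
\ref{thm:main} is the very recent solution of a conjecture of Gurjar
(\cite{FC26}, see also \cite{LS26}):
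\begin{equation}\label{gurjar}\tag{G}
\text{\em a normal germ that is a finite image of a smooth germ is a quotient
singularity.}
\end{equation}
If $m_i$ \emph{divides} every coefficient of $f^*D_i$, then $f$ lifts locally to
the cover obtained by taking $m_i$-th roots of the equations of the $D_i$. In this
case Theorem \ref{thm:main} can also be deduced from \eqref{gurjar}, and this is
enough for Corollary \ref{cor:dyn}. What is new in Theorem \ref{thm:main} and
Corollaries \ref{cor:list} and \ref{cor:pn} is that no divisibility is assumed.
The coefficients of $f^*D_i$ may be coprime (Example \ref{ex:seven}), and then
there is no such lifting. Our proofs of these statements do not use
\eqref{gurjar}. Combining the two results, we can extend \eqref{gurjar} to
Campana's orbifold base:

\begin{corollary}\label{cor:base}
Let $f\colon Y\to X$ be a surjective equidimensional morphism from a complex
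manifold onto a normal complex space of dimension $n$, and define $m_f$ as above.
Let $D=\sum D_i$ be a reduced divisor and let $2\leq m_i\leq m_f(D_i)$. Then every
germ $(X,x)$ is the quotient of $(\C^n,0)$ by a finite group, in such a way that
the quotient map has ramification index $m_i$ over $D_i$ and is unramified over
every other prime divisor.
\end{corollary}

\subsection{Strategy of proof}

We construct the quotient map $\C^n\to X$ as the evaluation map of a family of
holomorphic discs whose contact orders with $D_i$ are divisible by $m_i$.

The first problem is to find such discs which avoid $D_{\sing}$ but specialise to
a disc through $x$. Discs coming from $Y$ have the wrong contact orders. In
Section \ref{sec:exist} we construct the required discs for every klt pair
$(\C^n,\sum(1-\frac1{m_i})D_i)$. The argument is modelled on Mori's bend and break
\cite{Mor79}, with ramified reparametrisations in place of the Frobenius morphism.
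The result is a local relative of the existence theorems for rational curves in
\cite{KM99,Xu26,CT26}, on which it does not rely.

In Section \ref{sec:discs} we study the space $S$ of deformations of such a disc.
Its conormal vectors are meromorphic one-forms along the disc, and the inequality
$m_i\leq m_f(D_i)$ says that these forms become bounded on $Y$. By the maximum
principle this boundedness survives specialisation. It follows that the evaluation
map $S\to X$ is equidimensional and that $S$ is smooth at a general point over
$x$. A slice through this point is the desired $\C^n$. The idea of getting
positivity along curves from a finite cover goes back to Lazarsfeld \cite{Laz84}.
Smoothness is deduced from the uniqueness of limits of tangent spaces, as in the
work of Stutz \cite{Stu72}.

\section{Notations and basic results}

We work with reduced complex spaces, and manifolds are connected. For
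singularities of pairs we follow \cite{KM98}. We write $\DD\subset\C$ for the open
unit disc and $\cP_L$ for the vector space of polynomial maps $\C\to\C^n$ of
degree at most $L$. We often use that the complement of an analytic subset of
codimension at least two in a ball is simply connected.

Theorem \ref{thm:main} is local, so until the end of its proof we work in the
following situation.

\begin{setup}\label{setup}
The map $f\colon Y\to X$ is a finite surjective morphism between bounded open
neighbourhoods of $0\in\C^n$. The divisors $D_i=\mathrm{div}(h_i)$, for
$1\leq i\leq r$, are reduced, pass through $0$ and have no common components. All
coefficients of $f^*D_i$ are at least $m_i\geq2$. We set
\[
h=\prod h_i,\qquad D=\sum D_i,\qquad\Delta=\sum\Bigl(1-\frac1{m_i}\Bigr)D_i.
\]
\end{setup}

Locally on $Y$ we have $h_i\circ f=\prod w_l^{e_l}$ with
$e_l-1\geq e_l(1-\frac1{m_i})$. Hence, locally on $Y$,
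\begin{equation}\label{eq:lip}
|d(h_i\circ f)|\leq \mathrm{const}\cdot|h_i\circ f|^{1-1/m_i}.
\end{equation}

\begin{definition}
A \emph{chart} at $z\in X$ is a finite germ $u\colon(\C^n,0)\to(X,z)$ that is
unramified over $X\setminus D$ and such that, for each $i$, all coefficients of
$u^*D_i$ are equal to $m_i$.
\end{definition}

If $z\notin D$, the identity is a chart. If $z\in D_i\setminus D_{\sing}$, then
$(v_1^{m_i},v_2,\dots,v_n)$ is a chart, in local coordinates with $x_1=h_i$. We
call these charts \emph{standard}.

\begin{lemma}\label{lem:lift}
Let $u$ be a chart at $z$.
\begin{enumerate}
\item Let $g\colon(B,0)\to(X,z)$ be a holomorphic germ with $B$ smooth and
$g(B)\not\subset D$. If $g^{-1}(D_{\sing})$ has codimension at least two and each
$g^*D_i$ is divisible by $m_i$, then $g$ has exactly $\deg u$ liftings through $u$.
\item The chart $u$ is unique up to isomorphism. In suitable coordinates it is the
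quotient map of a finite complex reflection group, as in Theorem \ref{thm:main}.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $X\setminus D_{\sing}$ the map $u$ is locally standard, and $h_i\circ g$ is
locally an $m_i$-th power. So the germs of liftings of $g$ form a covering space
of degree $\deg u$ of $B\setminus g^{-1}(D_{\sing})$. If $B$ is a small ball, this
covering is trivial. The resulting liftings are bounded, so they extend to $B$.
This proves (1).

By (1), any two charts factor through each other, so they are isomorphic. Taking
$g=u$ we find $\deg u$ automorphisms of $(\C^n,0)$ over $X$. Hence $u$ is the
quotient by a finite group, which is linear in suitable coordinates by Cartan's
lemma. The quotient is smooth, so the group is generated by reflections
\cite{ST54}. The reflecting hyperplanes are the ramification divisors of $u$, and
the orders of their pointwise stabilisers are the ramification indices.
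\end{proof}

Thus we have to construct a chart at the origin. From now on we assume that
$0\in D_{\sing}$, so $n\geq2$.

\begin{lemma}\label{lem:klt}
The pair $(X,\Delta)$ is klt. There is an analytic subset
$\Sigma\subset D_{\sing}$, of codimension at least three in $X$, such that every
point of $X\setminus\Sigma$ has a chart.
\end{lemma}

\begin{proof}
Along a component of $f^*D_i$ with coefficient $e$, the Jacobian of $f$ vanishes
to order $e-1\geq e(1-\frac1{m_i})$. By the change of variables formula,
$\prod|h_i|^{-2(1-1/m_i)}$ is locally integrable on $X$. So $(X,\Delta)$ is klt.

The complete intersection
$X'=\{z_i^{m_i}=h_i,\ 1\leq i\leq r\}\subset X\times\C^r$ is smooth over
$X\setminus D_{\sing}$, hence normal. Its canonical divisor is the pull-back of
$K_X+\Delta$, so $X'$ is klt. A klt complex space has quotient singularities
outside an analytic subset of codimension at least three \cite[Lemma 5.8]{GK20}.
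A quotient singularity of $X'$ is covered by a finite map from $(\C^n,0)$ that is
\'etale in codimension one. Its composition with $X'\to X$ is a chart.
\end{proof}

\begin{lemma}\label{lem:jets}
There is a real number $\lambda>1$ such that for all integers $k_i\geq0$ and
$L\geq\sum k_i$ the set
\[
\{\gamma\in\cP_L\mid\gamma(0)=0,\ \ord_{t=0}(h_i\circ\gamma)\geq k_i\text{ for all }i\}
\]
has codimension at least $\lambda\sum(1-\frac1{m_i})k_i$ in $\cP_L$.
\end{lemma}

\begin{proof}
The codimension does not depend on $L$, so we can take $L$ large. Set
$M=\prod m_i$, $a_i=M(1-\frac1{m_i})$ and $H=\prod h_i^{a_i}$. Since $(X,\Delta)$
is klt, the log-canonical threshold $c$ of $H$ at $0$ satisfies $\lambda:=cM>1$.
With $e=\sum a_ik_i$, our set is contained in
\[
\{\gamma\in\cP_L\mid\gamma(0)=0,\ \ord_{t=0}(H\circ\gamma)\geq e\}.
\]
If $H$ is a polynomial, Musta\c t\u a's formula for the log-canonical threshold
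\cite{Mus02} says that this set has codimension at least $ce$. In general the set
does not change if we replace $H$ by a Taylor polynomial of large degree, and the
thresholds of these polynomials converge to $c$ \cite[Theorem 2.9]{DK01}.
\end{proof}

\section{Existence of divisible families}\label{sec:exist}

In this section we use only that $(X,\Delta)$ is klt.

\begin{definition}
A \emph{family} is a holomorphic germ $g\colon(\C^2,0)\to(X,0)$, in the variables
$(\sigma,t)$, such that $h(g(0,t))\not\equiv0$ and $g^{-1}(D_{\sing})=\{0\}$. A
\emph{marking} of $g$ is a choice of factorisations
\[
h_i\circ g=U_i\,Q_i^{m_i}R_i,
\]
where the $U_i$ are units, the $Q_i$ and $R_i$ are Weierstrass polynomials in $t$,
and $R:=\prod R_i$ satisfies $R(\sigma,0)\not\equiv0$. We set
$T=\prod Q_i^{m_i}R_i$. The \emph{type} of a marked family is the list of degrees
of the $Q_i$ and $R_i$. Its \emph{degree} is $k=\deg T=\sum k_i$, where
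$k_i=m_i\deg Q_i+\deg R_i$.
\end{definition}

For example, a general linear map is a family, and it has a marking with $Q_i=1$.

Suppose that $g$ is marked and that $g'\equiv g$ modulo $tT$. Then
$h_i\circ g'\equiv h_i\circ g$ modulo $tT$, and $g'=g$ on $\{tT=0\}$. So $g'$ is
again a family, marked by the same $Q_i$ and $R_i$, and
$g'(\sigma,0)=g(\sigma,0)$. By Weierstrass division we can therefore make $g$ a
polynomial of degree at most $k$ in $t$. We call this \emph{truncation}.

\begin{proposition}\label{prop:exist}
There is a marked family with $R=1$.
\end{proposition}

\begin{proof}
Suppose that there is none. Then for every marked family the number
\[
\mu(g):=\frac{\ord_\sigma g(\sigma,0)}{\ord_\sigma R(\sigma,0)}
\]
is positive and finite; note that $g(\sigma,0)\not\equiv0$ because
$0\in D_{\sing}$. It does not change under truncation, under rescaling of $t$, or
under a base change $\sigma\mapsto\sigma^e$. We will show that $\mu$ is bounded,
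and then that its supremum can be exceeded.

{\em Step 1. The parameter space.}
Fix a type, of degree $k$. Consider the tuples $(\gamma,(Q_i),(R_i))$ where
$\gamma\in\cP_k$ maps $\overline\DD$ into $X$, and $Q_i,R_i\in\C[t]$ are monic of
the given degrees with all roots in $\DD$. Let $Z$ be the analytic subset on which
$U_i:=(h_i\circ\gamma)/(Q_i^{m_i}R_i)$ is holomorphic on $\DD$ for all $i$. It is
defined by $k$ equations, so at each of its points
\begin{equation}\label{eq:dimZ}
\dim Z\geq\dim\cP_k-\sum(m_i-1)\deg Q_i
\geq\dim\cP_k-\sum\Bigl(1-\frac1{m_i}\Bigr)k_i .
\end{equation}
The values $U_i(0)$ and $R(0)$ are holomorphic functions on $Z$. Let $\bb$ be the
ideal generated by the $n$ coordinates of $\gamma(0)$. Call a point of $Z$
\emph{good} if $\gamma$ maps no root of $T$ into $D_{\sing}$. The points that are
not good form an analytic subset. Let $Z'$ be the union of the irreducible
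components of $Z$ that contain good points.

After truncation and rescaling of $t$, a marked family of the given type defines
an arc $\sigma\mapsto z(\sigma)$ in $Z'$ such that
\begin{enumerate}
\item[(a)] at $z(0)$ we have $\gamma(0)=0$ and $U_i(0)\neq0$ for all $i$;
\item[(b)] for $\sigma\neq0$ the point $z(\sigma)$ is good and satisfies
$R(0)\neq0$.
\end{enumerate}
By rescaling $t$ further we can bring $z(0)$ arbitrarily close to the point $o$
where $\gamma\equiv0$ and all $Q_i,R_i$ are powers of $t$.

Conversely, an arc in $Z$ with properties (a) and (b) defines a family
$g(\sigma,t)=\gamma_{z(\sigma)}(t)$. We mark it by keeping those factors of $Q_i$
and $R_i$ whose roots tend to $0$ with $\sigma$. Its degree is the order at $t=0$
of the polynomial $T$ attached to $z(0)$, and $\mu(g)$ is the quotient of the
orders of $\bb$ and $R(0)$ along the arc.

{\em Step 2. For each type, $\mu$ is bounded.}
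The function $F=R(0)\prod U_i(0)$ vanishes at every point of $Z'$ where
$\gamma(0)=0$. Otherwise an arc through this point whose other points are good
would define a marked family with $R=1$. By the Nullstellensatz there is an $N$
such that $F^N\in\bb$ on the intersection of $Z'$ with a neighbourhood of $o$.
Restricting to arcs, we get $\mu\leq N$ for all marked families of this type.

{\em Step 3. For every marked family $g_0$ there is a marked family $g$ with
$\mu(g)\geq\mu(g_0)$ and of degree at most $k_0:=2n/(\lambda-1)$.}
Among the marked families with $\mu\geq\mu(g_0)$ choose one, $g$, of minimal
degree $k$. Let $z(\sigma)$ be its arc, and let $V$ be a small representative of
an irreducible component of the germ $(Z,z(0))$ that contains the arc. Then the
$U_i(0)$ do not vanish on $V$, the general point of $V$ is good, and neither $\bb$
nor $R(0)$ is zero on $V$. Let $\widetilde V\to V$ be the normalised blow-up of
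$\bb$. As $\widetilde V$ is finite over $V\times\PP^{n-1}$, the fibres have
dimension at most $n-1$.

We claim that some component $E$ of the divisor defined by $\bb$ on $\widetilde V$
satisfies
\[
\ord_E\bb\geq\mu(g)\ord_ER(0).
\]
Only finitely many components meet the fibre over $z(0)$. If the claim fails,
there is a rational number $p/q<\mu(g)$ with $q\ord_E\bb\leq p\ord_ER(0)$ for all
of them. By normality, $R(0)^p\in\bb^q\mathcal O_{\widetilde V}$ near this fibre.
After a base change our arc lifts to $\widetilde V$, and we get $\mu(g)\leq p/q$.
This contradiction proves the claim.

An arc transversal to $E$ at a general point projects to an arc in $Z$ with
properties (a) and (b). It defines a marked family with $\mu\geq\mu(g)$. By
minimality this family has degree $k$. Hence $T=t^k$ on the image $W\subset V$ of
$E$, so all $Q_i$ and $R_i$ are powers of $t$ there. Thus the projection to
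$\cP_k$ maps $W$ injectively into the set of Lemma \ref{lem:jets}. On the other
hand $\dim W\geq\dim E-(n-1)=\dim V-n$. Together with \eqref{eq:dimZ} this gives
\[
\lambda\sum\Bigl(1-\frac1{m_i}\Bigr)k_i\leq n+\sum\Bigl(1-\frac1{m_i}\Bigr)k_i.
\]
Since $1-\frac1{m_i}\geq\frac12$, we obtain $k\leq k_0$.

{\em Step 4. Conclusion.}
There are only finitely many types of degree at most $k_0$. By Steps 2 and 3, the
supremum $\mu^*>0$ of $\mu$ over all marked families is finite, and it equals the
supremum over those of degree at most $k_0$.

Let $g$ have degree at most $k_0$. After a base change we can write
$R=\prod_j(t-c_j(\sigma))$ with $c_j(0)=0$ and $c_j\not\equiv0$. Say that $c_1$
has the largest order and is a root of $R_i$. After a further base change,
$-c_1=\beta^{m_i}$ for some $\beta\in\C\{\sigma\}$. We substitute
\[
t=c_1(\sigma)+(\tau+\beta(\sigma))^{m_i}.
\]
This is a finite map of germs which takes Weierstrass polynomials to Weierstrass
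polynomials, so it turns $g$ into a family $g'(\sigma,\tau)$. The factor $t-c_1$
of $R_i$ becomes an $m_i$-th power, and we mark $g'$ by moving this factor into
$Q_i^{m_i}$. Since $\tau=0$ gives $t=0$, we have $g'(\sigma,0)=g(\sigma,0)$ and
\[
\ord R'(\sigma,0)=\sum_{j\geq2}\ord c_j\leq\Bigl(1-\frac1{k_0}\Bigr)\ord R(\sigma,0).
\]
By our assumption $R'\neq1$, so
$\mu(g)\leq(1-\frac1{k_0})\mu(g')\leq(1-\frac1{k_0})\mu^*$. Taking the supremum
over $g$ gives $\mu^*\leq(1-\frac1{k_0})\mu^*$, which is absurd.
\end{proof}

\section{Tangent spaces of the space of discs}\label{sec:discs}

Shrinking $X$, we choose a holomorphic function $\delta\not\equiv0$ on $X$ that
vanishes on the branch locus of $f$, and so on $D$. If $u$ is a chart, then
$\det du$ divides $\delta\circ u$, as one sees by comparing orders along the
components of $u^{-1}(D)$. Hence
\begin{equation}\label{eq:inverse}
\text{the matrix }(\delta\circ u)\cdot(du)^{-1}\text{ is holomorphic.}
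\end{equation}

Let $g$ be the family given by Proposition \ref{prop:exist}. We truncate it and
add $tT\cdot v$ for a general $v\in\C^n$. Then $g$ is a polynomial in $t$, and
$\gamma_0:=g(0,\cdot)$ satisfies $\delta\circ\gamma_0\not\equiv0$. After rescaling
$t$ we have $\gamma_0(\overline\DD)\subset X$, and the only zero of
$\delta\circ\gamma_0$ on $\overline\DD$ is $t=0$. Let $\kappa$ be its order.

Fix $L\geq\max(\kappa,\deg_tg)$, and let $\cP\subset\cP_L$ be a small ball around
$\gamma_0$. For $\gamma\in\cP$ the set $\gamma(\overline\DD)$ lies in a fixed
compact subset of $X$, and $\delta\circ\gamma$ has exactly $\kappa$ zeros on
$\overline\DD$, all in $\{|t|<\frac12\}$. Set
\[
\cH=\{\gamma\in\cP\mid\text{for all $i$, every zero of $h_i\circ\gamma$ in $\DD$
has order divisible by }m_i\}.
\]
This is an analytic subset of $\cP$. Indeed, the monic polynomial with the same
zeros in $\DD$ as $h_i\circ\gamma$ depends holomorphically on $\gamma$, and being
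an $m_i$-th power is a closed algebraic condition.

Let $\nu\colon S\to\cH$ be the normalisation of an irreducible component of $\cH$
that contains the discs $g(\sigma,\cdot)$ for small $\sigma$. We write
\[
\gamma_s=\nu(s),\qquad\Gamma(s,t)=\gamma_s(t),\qquad\ev(s)=\gamma_s(0),\qquad
d=\dim\cP_L-\dim S.
\]
Let $q_s$ be the monic polynomial of degree $\kappa$ with the same zeros in $\DD$
as $\delta\circ\gamma_s$. For an analytic subset $B\subset D$, the set
$\Gamma^{-1}(B)\subset S\times\DD$ is finite over $S$, so its image
$S(B)\subset S$ is analytic. By the choice of $g$ we have
\begin{equation}\label{eq:nonempty}
S(D_{\sing})\neq S\qquad\text{and}\qquad\ev^{-1}(0)\neq\emptyset.
\end{equation}

\begin{definition}
For $s\in S$ let $N_s$ be the space of row vectors $\alpha=b/q_s$, where $b$ has
$n$ polynomial entries of degree at most $\kappa$, such that
$\alpha(t)\cdot df(y)$ is bounded on the curve
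\[
C_s=\{(y,t)\in Y\times\overline\DD\mid f(y)=\gamma_s(t)\}.
\]
Let $N_s^0\subset N_s$ be the subspace where $\deg b<\kappa$.
\end{definition}

We think of $\alpha$ as a meromorphic section of $\gamma_s^*\Omega_X$. Constant
row vectors belong to $N_s$, so $N_s=N_s^0\oplus\C^n$. For $c\in\DD$ we define
linear forms on $\cP_L$ by
\[
\ell_c(\alpha)(v)=\oint_{|t|=1}\frac{\alpha(t)v(t)}{t-c}\,dt\quad(\alpha\in N_s),
\qquad
\ell(\alpha)(v)=\oint_{|t|=1}\alpha(t)v(t)\,dt\quad(\alpha\in N_s^0).
\]
The map $\ell_c$ is injective. Indeed, if $\ell_c(\alpha)=0$, then
$b/((t-c)q_s)=O(t^{-L-2})$ at infinity, and $L\geq\kappa$ forces $b=0$. Since
$\ell(\alpha)=\ell_0(t\alpha)$, the map $\ell$ is injective too.

\begin{lemma}\label{lem:closed}
The set of pairs $(s,b)$ with $b/q_s\in N_s$ is closed. In particular $\dim N_s$
is upper semicontinuous, and $N_s$ and $N_s^0$ vary continuously on any open set
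where this dimension is constant.
\end{lemma}

\begin{proof}
If $\alpha=b/q_s\in N_s$, then $\alpha\cdot df$ is holomorphic on the
normalisation of $C_s$, which is a finite branched covering of $\overline\DD$. By
the maximum principle its norm is largest over $|t|=1$. So there is a constant
$K$, independent of $s$ and $b$, such that $b/q_s\in N_s$ if and only if
\[
|b(t)\cdot df(y)|\leq K\,\|b\|\,|q_s(t)|\qquad\text{for all }(y,t)\in C_s.
\]
The map $f$ is open. So if $s_j\to s$, every point of $C_s$ is a limit of points
of the $C_{s_j}$, and the inequality passes to the limit.
\end{proof}

\begin{lemma}\label{lem:good}
Let $s\in S^\circ:=S_{\reg}\setminus S(\Sigma)$.
\begin{enumerate}
\item The map $\nu\colon S\to\cP_L$ is an immersion at $s$.
\item The germ of $\ev$ at $s$ is a submersion onto $(\C^n,0)$ followed by a chart
at $\ev(s)$.
\item If $s\notin S(D_{\sing})$, then every linear form on $\cP_L$ that vanishes
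on $d\nu(T_sS)$ lies in $\ell(N_s^0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c_0=0,c_1,c_2,\dots$ be the distinct roots of $tq_s$, and let $u_j$ be a
chart at $\gamma_s(c_j)$. By \eqref{eq:nonempty} the set $\Gamma^{-1}(D_{\sing})$
has codimension at least two in $S\times\DD$. Each component of $\Gamma^*D_i$ is
finite over $S$, hence generically transversal to the discs $\{s'\}\times\DD$. So
its coefficient is divisible by $m_i$. By Lemma \ref{lem:lift} we can write
$\Gamma=u_j\circ\Gamma_j$ near $(s,c_j)$.

Choose small disjoint closed discs $\DD_j$ centred at the $c_j$. Let $\cB_j$ be
the Banach space of continuous maps $\DD_j\to\C^n$ that are holomorphic in the
interior, and set $\eta_j=\Gamma_j(s,\cdot)\in\cB_j$. The map
$\eta\mapsto u_j\circ\eta$ is holomorphic near $\eta_j$. Its differential at
$\eta_j$ is multiplication by the matrix $A_j(t)=du_j(\eta_j(t))$. By
\eqref{eq:inverse} the matrix $q_sA_j^{-1}$ is holomorphic. So the differential is
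injective, and its image contains $q_s\cB_j$ and is therefore closed of finite
codimension. By the inverse function theorem, a neighbourhood of $\eta_j$ is
mapped isomorphically onto a locally closed submanifold $M_j\subset\cB_j$, whose
tangent space at $\gamma_s|_{\DD_j}$ is $A_j\cB_j$.

Since $L\geq\kappa$, Hermite interpolation shows that
\begin{equation}\label{eq:hermite}
\cP_L\longrightarrow\bigoplus_j\cB_j/tq_s\cB_j\quad\text{is surjective.}
\end{equation}
Hence the restriction map $\cP_L\to\prod\cB_j$ is transversal to $\prod M_j$. The
preimage of $\prod M_j$ is a smooth germ $S'$ at $\gamma_s$, with tangent space
\[
\Theta=\{v\in\cP_L\mid A_j^{-1}v\text{ is holomorphic on }\DD_j\text{ for all }j\}.
\]
For $\gamma\in S'$ the zeros of $h\circ\gamma$ lie in the $\DD_j$, where $\gamma$
factors through a chart. Thus $S'\subset\cH$. The liftings $\Gamma_j$ show that
$S'$ contains the image of the germ $(S,s)$, which is an irreducible component of
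the germ $(\cH,\gamma_s)$. So this image equals $S'$. The normalisation of a
smooth germ is an isomorphism, which proves (1) and shows that
$d\nu(T_sS)=\Theta$.

We have $\ev=u_0\circ\Gamma_0(\cdot,0)$. The differential of $\Gamma_0(\cdot,0)$
sends $v\in\Theta$ to $(A_0^{-1}v)(0)$, and this map is surjective by
\eqref{eq:hermite}. This proves (2).

For (3), let $\psi$ be a linear form vanishing on $\Theta$. Then $\psi$ factors
through $\cP_L/q_s\cP_{L-\kappa}\simeq\bigoplus\cB_j/q_s\cB_j$. The residue
pairing is perfect, so $\psi(v)=\oint\alpha v\,dt$ for some $\alpha=b/q_s$ with
$\deg b<\kappa$. By \eqref{eq:hermite} the form $\psi$ vanishes on each
$A_j\cB_j/q_s\cB_j$, which means that $\alpha A_j$ is holomorphic at $c_j$.

By assumption all the charts $u_j$ are standard. If $\gamma_s(c_j)\notin D$, then
$\alpha$ is holomorphic at $c_j$. If $\gamma_s(c_j)\in D_i$, write
$\alpha=\sum\alpha_l\,dx_l$ in local coordinates with $x_1=h_i$. Then
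$\alpha_2,\dots,\alpha_n$ and $|\alpha_1|\cdot|h_i\circ\gamma_s|^{1-1/m_i}$ are
bounded near $c_j$. By \eqref{eq:lip} the product $\alpha\cdot df$ is bounded on
$C_s$, so $\alpha\in N_s^0$.
\end{proof}

By part (3) we have $\dim N_s^0\geq d$ on a dense subset of $S$. So Lemma
\ref{lem:closed} gives
\begin{equation}\label{eq:dimN}
\dim N_s\geq d+n\qquad\text{for every }s\in S.
\end{equation}

\begin{proposition}\label{prop:key}
Let $c\in\DD$ and $z\in X$, and let $W$ be an irreducible component of
$\{s\in S\mid\gamma_s(c)=z\}$. Then $\dim W=\dim S-n$. For $s$ in a dense open
subset of $W_{\reg}$ we have
\[
\dim N_s=d+n\qquad\text{and}\qquad d\nu(T_sW)=\ell_c(N_s)^\perp.
\]
\end{proposition}

\begin{proof}
Near a general point of $W_{\reg}$ the finite map $\nu|_W$ is an immersion, and
the distinct roots of $(t-c)q_s$ are holomorphic functions
$c_0\equiv c,\ c_1(s),\ c_2(s),\dots$ of $s\in W$. Let $s$ be such a point. Let
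$\alpha\in N_s$, and let $v\in T_sW$, which we identify with $d\nu(v)\in\cP_L$. We
claim that the rational function $\alpha v$ has no pole in $\DD$ and vanishes at
$c$.

Fix $j$. For $0<|t-c_j(s)|\ll1$ the point $\gamma_s(t)$ lies in
$\{\delta\neq0\}$, over which $f$ is a finite covering. So for some $e\geq1$ there
is a holomorphic map $y(s,\tau)$ with values in $Y$, defined for $s$ in a small
ball in $W$ and $0<|\tau|\ll1$, such that
\[
f(y(s,\tau))=\gamma_s(t),\qquad t=c_j(s)+\tau^e.
\]
Since $f$ is proper, $y$ extends holomorphically across $\tau=0$. Differentiating
along $v$ and along $\tau$ we get
\[
df\cdot\partial_vy=v(t)+(\partial_vc_j)\,\gamma_s'(t),\qquad
df\cdot\partial_\tau y=e\tau^{e-1}\gamma_s'(t).
\]
Therefore
\[
\alpha(t)v(t)=\bigl(\alpha(t)\cdot df(y)\bigr)
\Bigl(\partial_vy-\frac{\partial_vc_j}{e\tau^{e-1}}\,\partial_\tau y\Bigr).
\]
The first factor is bounded, so $\alpha v=O(|t-c_j|^{-1+1/e})$. A rational
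function with this growth has no pole at $c_j$. For $j=0$ we have
$\partial_vc_0=0$. Moreover $y(s,0)$ lies in the finite set $f^{-1}(z)$, so it
does not depend on $s$. Hence $\partial_vy=O(\tau)$, and $\alpha v$ vanishes at
$c$. This proves the claim.

By Cauchy's theorem $\ell_c(\alpha)(v)=0$, so
$d\nu(T_sW)\subset\ell_c(N_s)^\perp$. Since $W$ is a component of a set defined by
$n$ equations, \eqref{eq:dimN} gives
\[
\dim S-n\leq\dim W\leq\dim\cP_L-\dim N_s\leq\dim S-n.
\]
Thus all these inequalities are equalities.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We keep the notation of Section \ref{sec:discs}. By Lemma \ref{lem:lift} it is
enough to find a chart at $0$.

By Proposition \ref{prop:key} the fibres of $\Gamma\colon S\times\DD\to X$ have
dimension at most $\dim S-n+1$. Since $\dim\Sigma\leq n-3$, we get
$\dim S(\Sigma)\leq\dim S-2$. As $S$ is normal, $S\setminus S^\circ$ has
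codimension at least two.

By \eqref{eq:nonempty} the fibre $\ev^{-1}(0)$ has an irreducible component $W$.
Choose a point $w\in W_{\reg}$ that lies on no other component and satisfies the
conclusion of Proposition \ref{prop:key} for $c=0$. By Lemma \ref{lem:closed} and
\eqref{eq:dimN} we have $\dim N_s=d+n$ on a neighbourhood of $w$ in $S$. From now
on we work in this neighbourhood. There the subspaces
\[
\cT_s=\ell(N_s^0)^\perp\qquad\text{and}\qquad\cF_s=\ell_0(N_s)^\perp
\]
of $\cP_L$ vary continuously. Their dimensions are $\dim S$ and $\dim S-n$.

{\em The space $S$ is smooth at $w$.}
By Lemma \ref{lem:good}(3) and a comparison of dimensions, $d\nu(T_sS)=\cT_s$ on a
dense subset of $S^\circ$. By Lemma \ref{lem:good}(1) and continuity this holds on
all of $S^\circ$. Let $\pi\colon\cP_L\to\C^{\dim S}$ be a general linear map. Then
$\pi\circ\nu$ is finite at $w$, and $\pi$ is injective on $\cT_w$, hence on
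$\cT_s$ for $s$ near $w$. So $\pi\circ\nu$ is a finite map from the normal germ
$(S,w)$ onto a smooth germ which is \'etale outside a subset of codimension at
least two. It is therefore an isomorphism. We use $\nu$ to identify $(S,w)$ with a
submanifold of $\cP_L$.

{\em Construction of the chart.}
Let $s\in S^\circ$. Near $s$, the fibre of $\ev$ through $s$ is the fibre of the
submersion of Lemma \ref{lem:good}(2), so it is smooth. By Proposition
\ref{prop:key} and continuity its tangent space at $s$ is $\cF_s$.

Let $\Lambda\subset\cP_L$ be a general linear subspace of codimension $\dim S-n$,
and set $M=S\cap(w+\Lambda)$. We have $\Lambda\oplus\cF_w=\cP_L$ and $\cF_w=T_wW$.
So near $w$ the space $M$ is a manifold of dimension $n$ which meets $W$ only in
$w$. Thus
\[
u=\ev|_M\colon(M,w)\longrightarrow(X,0)
\]
is finite. Since $\Lambda$ is general, $M\setminus S^\circ$ has codimension at
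least two in $M$.

For $s\in M\cap S^\circ$ near $w$ we have $T_sM\cap\cF_s=0$. So the submersion of
Lemma \ref{lem:good}(2) restricts to an isomorphism on the germ $(M,s)$, and the
germ of $u$ at $s$ is a chart at $\ev(s)$. The conditions defining a chart can be
checked in codimension one. Hence $u$ is a chart at $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:list}]
The discriminant of a reflection group is weighted homogeneous, and it is a free
divisor \cite[Chapter 6]{OT92}. The stabiliser of a point $v\in\C^n$ is generated
by the reflections fixing $v$. So by the uniqueness of charts, $D$ is singular at
the image of $v$ if and only if $v$ lies on at least two reflecting hyperplanes.
This proves (1).

A reflection group is a product of irreducible ones and of trivial factors, and
its discriminant is the corresponding product. By the Shephard--Todd
classification \cite{ST54}, the irreducible groups of rank at least two in which
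all reflecting hyperplanes have pointwise stabilisers of the same order $e\geq3$
are
\[
G_4,\ G_5,\ G_{20},\ G_{25},\ G_{32}\quad(e=3),\qquad G_8\quad(e=4),\qquad
G_{16}\quad(e=5).
\]
By \cite{OS88} their discriminants are, in this order, those of the Coxeter groups
$A_2$, $B_2$, $I_2(5)$, $A_3$, $A_4$, $A_2$, $A_2$. The first three are the curves
$x^2=y^3$, $x^2=y^4$ and $x^2=y^5$. Now (2), (3) and (4) follow from Theorem
\ref{thm:main}, applied with all $m_i$ equal to $3$, $4$ and $6$ respectively.
Products of these groups and of cyclic groups give the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dyn}]
The map $f$ permutes the components of $D$. After passing to an iterate we have
$f^*D_i=q_iD_i$, and $q_i\geq2$ by assumption. Then $m_{f^3}(D_i)\geq8$, so
Corollary \ref{cor:list}(4) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:base}]
Choose $y\in f^{-1}(x)$ and a smooth germ $Y'\subset(Y,y)$ of dimension $n$ that
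meets $f^{-1}(x)$ only in $y$. Then $Y'\to(X,x)$ is finite and surjective. By
\eqref{gurjar} there is a quotient map $p\colon V=(\C^n,0)\to(X,x)$, by a finite
group $G_0$, that is \'etale over $X_{\reg}$. Since $f$ is equidimensional,
$f^{-1}(X_{\sing})$ has codimension at least two, so $f$ lifts to
$\tilde f\colon(Y,y)\to V$.

The divisor $p^*D_i$ is reduced, and all coefficients of $\tilde f^*p^*D_i$ are at
least $m_i$. The components of this divisor are Cartier, so the same bound holds
for its restriction to $Y'$. Theorem \ref{thm:main}, applied to $Y'\to V$, gives a
chart $u$ for the divisors $p^*D_i$ and the integers $m_i$. These data are
invariant under $G_0$. By Lemma \ref{lem:lift} each element of $G_0$ lifts to the
chart in $\deg u$ ways. Thus $p\circ u$ is Galois, and it has the required
ramification indices.
\end{proof}

\section{Completely ramified divisors in projective space}

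\begin{proof}[Proof of Corollary \ref{cor:pn}]
The prime divisors $P_i$ with $m_i:=m_f(P_i)\geq2$ lie in the branch locus, so
there are finitely many of them. The map $f$ lifts to a finite homogeneous map
$F\colon\C^{n+1}\to\C^{n+1}$, and the cones $D_i$ over the $P_i$ satisfy
$m_F(D_i)=m_i$. By Theorem \ref{thm:main} we have $(\C^{n+1},0)\simeq(V/G,0)$ for
a reflection group $G$ with discriminant $D=\sum D_i$. Write
$V=V^G\oplus\bigoplus V_j$ and $G=\prod G^{(j)}$, where $G^{(j)}$ acts irreducibly
on $V_j$.

We claim that all basic invariants of $G^{(j)}$ have the same degree. The Euler
vector field of $\C^{n+1}$ is tangent to $D$, so it lifts to the standard charts.
By Hartogs' theorem it lifts to a $G$-invariant vector field $\xi$ on $(V,0)$,
whose flow fixes the origin. The $V_j$ are pairwise non-isomorphic non-trivial
irreducible representations of $G$. So the linear part of $\xi$ acts on $V_j$ as a
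scalar $\lambda_j$. Let $\mm$ be the maximal ideal of $\mathcal O_{V,0}^G$. The
Euler field acts as the identity on $\mm/\mm^2$. If $I$ is a basic invariant of
$G^{(j)}$ of degree $e$, we therefore have $\xi(I)-I\in\mm^2$. Taking homogeneous
parts of degree $e$ gives $(e\lambda_j-1)I\in\mm^2$. Hence $e=1/\lambda_j$, which
proves the claim.

By the table of degrees in \cite{ST54}, an irreducible reflection group whose
degrees are all equal has rank at most two. In rank two its discriminant is
homogeneous in the two basic invariants, so it is a union of lines. There are at
least three lines, since otherwise the chart would be a product and the group
would be reducible. The klt condition (Lemma \ref{lem:klt}) says that
$\sum(1-\frac1{m_i})<2$, where the sum runs over these lines. So there are exactly
three lines, and their multiplicities form one of the listed triples.

Thus the germ $(\C^{n+1},D)$ is analytically isomorphic to the germ of an
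arrangement as in the statement. Both divisors are cones, so the differential of
the isomorphism at the origin identifies them, component by component.

Conversely, each listed triple is the branching datum of a Galois covering
$\PP^1\to\PP^1$ with branch points $0,1,\infty$. Take the product of the
homogeneous liftings $\C^2\to\C^2$ of such coverings, of power maps
$x\mapsto x^m$, and of identity maps. This is a finite map
$u\colon V\to\C^{n+1}$ with the prescribed ramification indices along the
arrangement, and it is homogeneous on each factor. Let $\varphi\colon\C^{n+1}\to V$
be given by general forms, with degrees chosen so that $u\circ\varphi$ is
homogeneous. Then $\varphi$ is finite, and it pulls back each ramification
hyperplane of $u$ to a reduced divisor. So $u\circ\varphi$ induces the required
morphism $\PP^n\to\PP^n$. Finally, the maximum of $3a+b$ subject to
$2a+b\leq n+1$ is $\lfloor3(n+1)/2\rfloor$.
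\end{proof}

\begin{example}\label{ex:seven}
The permutations $(1\,2\,3)(4\,5)(6\,7)$ and $(1\,7\,5)(2\,4)(3\,6)$ generate a
transitive group, and their product also has cycle type $(3,2,2)$. By the Riemann
existence theorem and the Hurwitz formula there is a rational function of degree
seven with multiplicities $3,2,2$ over each of $0,1,\infty$. For its homogeneous
lifting $F\colon\C^2\to\C^2$, each component $D_i$ of $\{xy(x-y)=0\}$ has
$m_F(D_i)=2$, while the coefficients of $F^*D_i$ are coprime. So $F$ does not
factor through the quotient map provided by Theorem \ref{thm:main}.
\end{example}

\end{document}
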